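\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rema}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\pfbox}{\hspace*{\fill}\mbox{$\rule{1ex}{1.4ex}$}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\begin{center}
\begin{LARGE}
{\bf The convergence of marginal deformations of unitary conformal and
superconformal field theories}
\end{LARGE}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\section{Introduction}

A two-dimensional conformal field theory (cf. \cite{BPZ}, \cite{S})
assigns an operator to each surface swept out by interacting strings,
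in such a way that sewing surfaces composes the operators. For the
holomorphic genus zero part of a theory, Huang \cite{H1} showed that
this structure is the same as a vertex operator algebra, and Barron
\cite{B} obtained the corresponding result for superspheres with
Neveu-Schwarz tubes and vertex operator superalgebras. In both works
formal series are turned into geometry by proving that they converge.
These results concern one theory at a time.

The theories of most interest in string theory come in families.
Superconformal theories attached to Calabi-Yau manifolds are expected
to form moduli spaces \cite{D}, \cite{KS}, whose general points are not
rational, and the construction of such spaces is among the problems
posed in \cite{H2}. The standard way to move in a family is conformal
perturbation theory: the derivative of an amplitude is the regularized
integral of a marginal field over the surface. This variational formula
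is developed in \cite{Ku}, \cite{RSZ}, \cite{FK} and \cite{Be}, and
obstructions to iterating it are studied in \cite{Kr}. When the
marginal field is a product of currents, Moriwaki \cite{M} constructs
the deformed theory in closed form. In general one obtains only a formal
power series in the coupling constant, and we know of no published
theorem asserting that it converges. Its $p$-th term is an integral over
$p$ points with nested subtractions, and in an irrational theory there
is no formula for the integrand.

In this paper we prove convergence for every unitary theory satisfying
Segal's axioms, with or without fermions. We assume neither rationality
nor any estimate on correlation functions. There are two steps. First,
we show that the amplitude of a sphere with many well separated tubes
is at most exponential in a scale invariant volume. For this we puncture
the sphere at the vertices of a tiling, double it, and cut the double
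along the doubled edges into pieces of bounded shape. Second, we write
the subtractions as projections inserted along circles, and obtain a
linear hierarchy of equations in which one derivative costs one power of
the volume. The first step is in the spirit of the chessboard estimates
of \cite{FILS}. The hierarchy is solved by the method of Ovsyannikov
(cf. \cite{N}), much as in Lanford's work on hard spheres \cite{La}.
Operators attached to configurations of discs are also used in
\cite{HT}, for conformal nets.

The main result (Theorem \ref{main}) is that in any deformation which is
marginal to all orders, all genus zero amplitudes converge as soon as the
series for the marginal field itself does. The radius of convergence
does not depend on the number or the positions of the tubes, and for
states of dimension at most $\Lambda$ it is at least $e^{-o(\Lambda)}$.
Some condition on the marginal field is necessary, since the coupling
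constant may be replaced by a divergent series. We show that the
condition holds along geodesics of the Zamolodchikov metric, and for the
other usual parametrizations. It follows that these geodesics are real
analytic and are equal to the sums of their perturbation series. We also
show that the spectrum seen by amplitudes of low lying states remains
discrete, at all energies, in one fixed disc of complex couplings.

We do not decide which fields are marginal to all orders. Nor do we prove
that the sum of a formal deformation is again unitary, or that it extends
to higher genus.

\section{Surfaces with tubes and unitary conformal field theories}

By a {\it surface with tubes} we mean a compact oriented Riemannian spin
surface in which each boundary circle is declared incoming or outgoing
and has a neighborhood identified with a flat cylinder of circumference
$2\pi$, of Neveu-Schwarz or Ramond type. Fix a rotation invariant metric
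$e^{2\sigma_*}|dz|^2$ on the unit disc which equals $|dz|^2/|z|^2$ near
the boundary. We call this surface, with outgoing boundary, the {\it cap}.
We use Segal's definition \cite{S} in its Riemannian form (cf. \cite{G}).

\begin{defn}\label{cft}
{\em A} unitary conformal field theory with central charge $c$ {\em
consists of $\mathbb{Z}_2$-graded Hilbert spaces $H$ and $H_R$, attached
to Neveu-Schwarz and Ramond circles, and of an even Hilbert-Schmidt
operator $Z(\Sigma)$ for each isomorphism class of surfaces with tubes,
from the tensor product of the incoming spaces to that of the outgoing
spaces, satisfying the following axioms:

(1)} Sewing axiom: {\em Disjoint union corresponds to tensor product, and
sewing outgoing circles of one surface to incoming circles of another
corresponds to composition. Changing a circle from incoming to outgoing
corresponds to a partial transposition, which preserves the
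Hilbert-Schmidt norm.

(2)} Weyl axiom: {\em If $\sigma$ vanishes near the boundary and $K$ is the
curvature of $g$, then
\[Z(\Sigma,e^{2\sigma}g)=\exp\Bigl(\frac{c}{24\pi}\int_\Sigma
(|d\sigma|^2+2K\sigma)\,dA\Bigr)Z(\Sigma,g).\]

(3)} Reflection axiom: {\em The mirror image of $\Sigma$ has amplitude
$Z(\Sigma)^*$.

(4)} Positive energy axiom: {\em The Neveu-Schwarz cylinder of length
$\tau$ has amplitude $e^{-\tau(D-c/12)}$, where $D\geq0$ is self-adjoint.
The cap has amplitude $\zeta_*\Omega$, where $\zeta_*\neq0$,
$\|\Omega\|=1$ and $D\Omega=0$.

(5)} Continuity axiom: {\em $Z(\Sigma)$ is continuous, in the
Hilbert-Schmidt norm, in smooth families of surfaces.}
\end{defn}

Here $D=L(0)+\bar L(0)$. A unitary superconformal field theory gives such
a structure when the odd moduli are set to zero. For a theory without
fermions one ignores the spin structures. By (1) and (3), the amplitude
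of the double of $\Sigma$ has absolute value $\|Z(\Sigma)\|_{HS}^2$.

A {\it configuration} is a tuple $X=(B_0;B_1,\dots,B_n)$, $n\geq1$, of
closed round discs in $\C$, with centers $x_i$ and radii $\rho_i$, such
that $B_1,\dots,B_n$ are disjoint and lie in the interior of $B_0$. We call
$\partial B_0$ the {\it output} and the other circles the {\it inputs}.
The closed region $N_X$ between them is a sphere with $1+n$ Neveu-Schwarz
tubes. Give it a metric $e^{2\sigma}|dz|^2$ equal to $|dz|^2/|z-x_i|^2$
near each $\partial B_i$. Capping the inputs shows that
$Z(N_X)\Omega^{\otimes n}=\zeta\Omega$ with $\zeta\neq0$. We put
\[\nu(X)=\zeta^{-1}Z(N_X):H^{\otimes n}\longrightarrow H .\]
This operator does not depend on $\sigma$, and is unchanged when $X$ is
translated or dilated. If $X\circ_iX'$ is obtained by placing a rescaled
copy of $X'$ in $B_i$, then
\begin{equation}\label{sew}
\nu(X\circ_iX')=\nu(X)\circ_i\nu(X'),
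\end{equation}
since the two sides are proportional and agree on vacuum vectors. For the
annulus $A_\tau=\{e^{-\tau}\leq|z|\leq1\}$ we have $\nu(A_\tau)=e^{-\tau D}$.

\section{The stability of sewing}

Fix a theory and a number $0<\ell\leq\frac1{10}$. Throughout, $C$ denotes a
constant depending only on the theory and on $\ell$, and $C_0$ an absolute
constant. Their values may change from line to line.

The {\it collar} of a circle with center $x$ and radius $\rho$ is the
annulus $e^{-\ell}\rho\leq|z-x|\leq e^\ell\rho$. A configuration is {\it
$\ell$-separated} if its $n+1$ collars are disjoint. Define
\[s(z)=\min_{1\leq i\leq n}\,(|z-x_i|+\rho_i),\qquad
\vol X=\int_{N_X}s(z)^{-2}\,d^2z .\]
Thus $s(z)$ is the radius of the smallest disc about $z$ containing an
input, and $s$ is $1$-Lipschitz. For each circle $(x,\rho)$ of a separated
configuration,
\begin{equation}\label{scale}
s(z)\leq|z-x|+\rho\ \mbox{ for all }z,\qquad
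s(z)\geq\ell\rho/2\ \mbox{ if }|z-x|=\rho .
\end{equation}
The second inequality holds because the collar contains the disc of radius
$\ell\rho/2$ about $z$ and meets no other circle. By the first, each collar
contributes at least $1/C$ to the volume. Hence
\begin{equation}\label{count}
\mbox{the number of circles is at most }C\vol X .
\end{equation}

\begin{thm}\label{stable}
There is a constant $b>0$, depending only on the theory and on $\ell$, such
that $\|\nu(X)\|\leq e^{b\vol X}$ for every $\ell$-separated configuration
$X$.
\end{thm}

{\it Proof}: Let $B_0$ be the unit disc and put $\epsilon=\ell/1000$. Tile
the plane by the maximal dyadic squares $S$ whose side $h(S)$ is at most
$\epsilon\min_Ss$. Then $\epsilon s/3\leq h(S)\leq\epsilon s$ on $S$, so
the sides of touching squares differ by a factor of at most $2$.

Call a square {\it bad for the circle $(x,\rho)$} of $X$ if it contains a
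point within $\ell\rho/10$ of that circle. By (\ref{scale}), such a square
has side between $\rho/C$ and $3\epsilon\rho$. So it lies in the interior
of the collar, and each circle has at most $C$ bad squares. The other
squares meeting $N_X$ are contained in it; call them {\it good}. Each
contributes at least $\epsilon^2/9$ to $\vol X$. Altogether at most
$C\vol X$ squares meet $N_X$.

Let $\Gamma$ be the union of the boundaries of the good squares. About each
vertex $p$ of the tiling which lies on $\Gamma$, remove from $N_X$ an open
disc of radius $r_p$ equal to one tenth of the smallest side of a square
containing $p$. The discs of radius $2r_p$ are disjoint, they stay at
distance more than $\ell\rho/20$ from each circle $(x,\rho)$ of $X$, and
they meet $\Gamma$ in radii. Call the resulting surface $N$. It belongs to
a configuration with $m\leq C\vol X$ inputs, and $\nu(X)$ is obtained from
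the operator of that configuration by inserting $\Omega$ in the new inputs.
Therefore
\begin{equation}\label{ratio}
\|\nu(X)\|\leq|\zeta|^{-1}\|Z(N)\|_{HS},
\end{equation}
where $\zeta$ is the normalizing constant of $N$ for any allowed metric.

We choose the metric by a local rule. Let $\{\varphi_S\}$ be the partition
of unity obtained by normalizing rescaled copies of a fixed bump function,
and start from $-\sum_S\varphi_S\log h(S)$. Near each boundary circle
$(x,\rho)$ of $N$, interpolate between this function and $-\log|z-x|$ with a
fixed radial cutoff. The cutoff is supported within distance $\rho$ of a
new circle, and within distance $\ell\rho/20$ of an old one. The resulting
function $\sigma$ satisfies $|\nabla\sigma|\leq C/s$. Extend it to $B_0$
by filling each input with a rescaled cap. The Weyl axiom and an
integration by parts give
\[\zeta=\zeta_*^{1-m}\exp\Bigl(\frac c{24\pi}\int_{B_0}
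(|\nabla\sigma|^2-|\nabla\sigma_*|^2)\,d^2z\Bigr).\]
Each cap contributes the same amount to the integral. Hence
$|\zeta|^{-1}\leq e^{C\vol X}$.

It remains to bound the amplitude of the double $\hat N$ of $N$. The set
$\Gamma\cap N$ is a disjoint union of at most $C\vol X$ segments, each
joining two new circles and orthogonal to both. The double of such a
segment is an analytic simple closed curve in $\hat N$, so it is the core
of a thin conformal cylinder. Up to isometry there are finitely many
possibilities for a neighborhood of this curve, since the metric there is
determined by a bounded number of dyadic squares of comparable size. For
each possibility, fix a Weyl transformation, supported close to the curve,
which makes a neighborhood of it a flat cylinder of circumference $2\pi$.
We may take the supports disjoint. Performing all these transformations
changes $Z(\hat N)$ by a factor between $e^{-C\vol X}$ and $e^{C\vol X}$.

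Now cut $\hat N$ along all these curves. The pieces are the doubles of the
components of $N\setminus\Gamma$. Each component is either a good square
with some discs removed, or lies in the union of the bad squares of one
circle of $X$. Hence the pieces, with their metrics and spin structures,
range over finitely many compact smooth families. (The continuous
parameters are the position and size of that circle relative to its
squares, and the rotations of the tubes.) By the continuity axiom their
Hilbert-Schmidt norms are at most $C$. No piece is sewn to itself, since
each segment separates a good square from a different component. A
contraction of two tensors has Hilbert-Schmidt norm at most the product of
their norms. Sewing on one piece at a time, we obtain
$\|Z(N)\|^2_{HS}=|Z(\hat N)|\leq e^{C\vol X}$. The theorem follows from
(\ref{ratio}). $\pfbox$

\section{The linear algebra of bands and formal marginal deformations}

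Since $e^{-\tau D}$ is Hilbert-Schmidt for every $\tau>0$, the number of
eigenvalues of $D$ below $\Lambda$ is $e^{o(\Lambda)}$. Fix $\Lambda_0>2$
outside the spectrum. For $k\geq1$ choose
$\Lambda_k\in[\Lambda_0+k-\frac12,\Lambda_0+k]$ as far from the spectrum as
possible. Then
\[\gamma_k=\min\bigl(1,\ \min_{j\leq k}\operatorname{dist}(\Lambda_j,
\operatorname{spec}D)\bigr)\qquad\mbox{satisfies}\qquad\log\gamma_k=o(k).\]
Let $V_0$ be the spectral subspace of $D$ for $[0,\Lambda_0)$, and $V_k$
that for $(\Lambda_{k-1},\Lambda_k)$. We call these finite-dimensional
spaces the {\it bands}. Let $\Pi_k$ be the projection onto $V_k$, and put
\[P_k=\sum_{j\leq k}\Pi_j,\qquad Q_k=1-P_k,\qquad V=\bigoplus_kV_k,\qquad
\bar V=\prod_kV_k .\]

Consider even formal power series
\[\nu_t(X)\in\operatorname{Hom}(V^{\otimes n},\bar V)[[t]],\qquad
D_t\in\prod_k(\operatorname{End}V_k)[[t]],\qquad O_t\in V_0[[t]],\]
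where the coefficients of $\nu_t(X)$ are Borel functions of $X$, and where
$\nu_0=\nu$ and $D_0=D$. We impose two conditions.

{\it Covariance}: $\nu_t(X)$ is equivariant under permutations of the inputs
and invariant under translations and dilations, and
\[\nu_t(A_\tau)=e^{-\tau D_t},\quad
\nu_t(X\circ_iA_\tau)=\nu_t(X)\circ_ie^{-\tau D_t},\quad
\nu_t(A_\tau\circ_1X)=e^{-\tau D_t}\nu_t(X).\]

{\it Marginality}: $D_tO_t=2O_t$.

By covariance, $\nu_t$ extends to tuples of discs with arbitrary radii,
provided that the inputs have distinct centers: shrink the inputs, enlarge
the output, and compensate by operators $e^{\tau D_t}$. For
$z\neq x_1,\dots,x_n$, let $\nu_t(X|z)$ be $r^{-2}$ times the amplitude of
$X$ with one more input, of center $z$ and radius $r$, in which $O_t$ is
inserted. By marginality it does not depend on $r$. Let $Y_t(\xi)$ denote
$\nu_t(X|\xi)$ when $X$ consists of two copies of the unit disc. This is the
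vertex operator of $O_t$, and
\begin{equation}\label{Ycov}
Y_t(e^{-\tau}\xi)=e^{2\tau}e^{-\tau D_t}Y_t(\xi)e^{\tau D_t}.
\end{equation}
To avoid infinite sums, we {\it define}
\[\nu_t(X)\circ_iY_t(\xi)=\rho_i^2\,\nu_t(X|x_i+\rho_i\xi),\qquad
Y_t(\xi)\circ\nu_t(X)=\rho_0^2\,\nu_t(X|x_0+\rho_0\xi).\]
A composition through $Q_k$ means this expression minus the composition
through the finite rank operator $P_k$. With these conventions, let $\A_t$
stand for the finite part of the integral of $Y_t$ over the unit disc:
\begin{align}
\A_t\Pi_k&=\int_{|\xi|<1}Q_kY_t(\xi)\Pi_k\,d^2\xi
-\sum_{j<k}\int_{|\xi|>1}\Pi_jY_t(\xi)\Pi_k\,d^2\xi,\label{Ain}\\
\Pi_k\A_t&=-\int_{|\xi|>1}\Pi_kY_t(\xi)Q_k\,d^2\xi
+\sum_{j<k}\int_{|\xi|<1}\Pi_kY_t(\xi)\Pi_j\,d^2\xi.\label{Aout}
\end{align}
In $\nu_t(X)\circ_i\A_t$ we use (\ref{Ain}), and in $\A_t\circ\nu_t(X)$ we
use (\ref{Aout}). The composition is taken under the integral sign.

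\begin{defn}\label{formal}
{\em A} formal marginal deformation {\em is a triple $(\nu_t,D_t,O_t)$
satisfying covariance, marginality and the variational formulas
\begin{align}
\partial_t\nu_t(X)&=\int_{N_X}\nu_t(X|z)\,d^2z
+\sum_{i=1}^n\nu_t(X)\circ_i\A_t-\A_t\circ\nu_t(X),\label{flow}\\
\partial_tD_t\,\Pi_k&=-\int_0^{2\pi}\Pi_kY_t(e^{i\theta})\Pi_k\,d\theta.
\label{flowD}
\end{align}
The integrals are required to converge absolutely for each matrix
coefficient and each power of $t$.}
\end{defn}

This is the variational formula of \cite{RSZ}, written in a frame in which
the bands do not move. Indeed, if (\ref{flow}) holds for some operator
$\A_t$, then applying it to $A_\tau$ and letting $\tau\to\infty$ determines
the off-diagonal blocks of $\A_t$ to be those above. The diagonal blocks can
be removed by a change of frame, and then (\ref{flowD}) is the diagonal part
of (\ref{flow}) for annuli. We have kept only those properties of a family
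of theories which the proof uses.

The formulas determine $\nu_t$ and $D_t$ recursively from $O_t$. We will see
in Remark \ref{exist} that marginality is the only obstruction to this
recursion. So a formal marginal deformation is just the perturbation series
of a field which is marginal to all orders.

\section{Patterns of circles and their variation}

Fix a formal marginal deformation and an integer $\kappa\geq0$. Write
$\Lambda=\Lambda_\kappa$, $\gamma=\gamma_\kappa$ and $L=3\ell$. The constants
$C$ do not depend on $\kappa$ or on the deformation.

\begin{defn}
{\em A} pattern {\em is a finite family of at least two round circles with
disjoint collars, one of which (the} output{\em ) encloses all the others,
together with a label in $\{0,\dots,\kappa\}$ for each circle. The circles
enclosing no other circle are the} inputs. {\em The inputs and the output are}
external, {\em and the remaining circles are} seams.
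\end{defn}

The external circles of a pattern $T$ form a separated configuration. We
write $N_T$, $s_T$ and $\vol T$ for its surface, scale function and volume,
and call the integral of $s_T^{-2}$ over a subset the volume of that subset.
Statements (\ref{scale}) and (\ref{count}) hold for all the circles of $T$,
with the same proofs. The seams divide $N_T$ into {\it regions}. A {\it link}
is a region which is an annulus of modulus $L$ (that is, with ratio of radii
$e^L$) between two concentric seams having the same label.

The {\it value} $\val_tT$ is the composite of the amplitudes of the regions,
with $\Pi_k$ at each external circle of label $k$, and $Q_k$ at each seam of
label $k$. Precisely, we expand every $Q_k$ as $1-P_k$. The term $1$ means
that the seam is erased, and the term $P_k$ means that the surface is cut
there and the two amplitudes are composed through $P_k$. Thus $\val_tT$ is a
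finite sum of finite-dimensional compositions. Inserting $O_t$ at $z$ in each
term defines $\val_t(T|z)$. We will use the following observation.
\begin{equation}\label{redundant}
\begin{minipage}{0.85\textwidth}
A string of concentric seams of label $k$, with nothing between them, has
the same effect as any one of them.
\end{minipage}
\end{equation}
Indeed, by covariance all terms in which at least one of these seams is cut
are equal up to sign, and their signs add up to $-1$.

A {\it diagram} is a composite, along a rooted tree and with matching labels,
of patterns and of symbols $E_k$, $k\leq\kappa$, where
$\val_tE_k=e^{LD_t}\Pi_k$. Define the {\it size} $|T|$ and the {\it weight}
$w(T)$ of a diagram to be additive and multiplicative, respectively, with
\[|E_k|=1,\qquad w(E_k)=e^{L\Lambda_k},\]
and, for a pattern,
\[|T|=\vol T,\qquad
w(T)=e^{b\vol'T}\prod_{\rm links}e^{-L(\Lambda_k+\gamma)} .\]
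Here $k$ is the label of the link, and $\vol'T$ is the total volume of the
regions which are not links.

\begin{prop}\label{initial}
For every diagram, $\|\val_0T\|\leq w(T)$.
\end{prop}

{\it Proof}: By (\ref{sew}), at $t=0$ the value of a pattern is an actual
composite of bounded operators and orthogonal projections. A link
contributes $Q_ke^{-LD}Q_k$, of norm at most $e^{-L(\Lambda_k+\gamma)}$. Any
other region is the surface of a separated configuration, whose scale
function is at least $s_T$ by (\ref{scale}). To it we apply Theorem
\ref{stable}. Finally $\|e^{LD}\Pi_k\|\leq e^{L\Lambda_k}$. $\pfbox$

\begin{lem}\label{geometry}
(a) Erasing a seam does not change $s_T$. Cutting along a seam gives two
patterns, and on the surface of each the new scale function lies between
$s_T$ and $Cs_T$.

(b) Adding an input of center $z$ and radius $r\leq s_T(z)$ increases the
volume of any set by at most $2\pi\log(s_T(z)/r)$.

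(c) Shrinking an input concentrically, by any factor, increases the volume
of any subset of $N_T$ by at most $C$.

(d) There is a constant $C_1\geq1$, depending only on $\ell$, which bounds the
volume of every link, and of every concentric annulus of modulus $L$ swept
out when an input is shrunk or the output is enlarged.
\end{lem}

{\it Proof}: (a) Let the seam be $(x,\rho)$. The lower bound follows from
(\ref{scale}). If $z$ is outside the seam and $(x_i,\rho_i)$ is an input inside
it, then $|z-x_i|\geq(1-e^{-\ell})|z-x|\geq\frac\ell4(|z-x|+\rho)$. If $z$ is
inside the seam, then the new scale function is at most $2\rho$, while
$|z-x_i|+\rho_i\geq\ell\rho$ for each input outside it.

(b) Since $s_T(z+y)\leq s_T(z)+|y|$, the increase is at most
\[\int_\C\bigl((|y|+r)^{-2}-(|y|+s_T(z))^{-2}\bigr)\,d^2y=2\pi\log(s_T(z)/r).\]

(c) In the same way, the increase is at most
$\int_{|y|>\rho}(|y|^{-2}-(|y|+\rho)^{-2})\,d^2y$, a constant.

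(d) Let $x$ be the center of the annulus. Disjointness of the collars gives
$s(z)\geq\ell|z-x|/2$ on it in each case. $\pfbox$

The next lemma says that inserting the marginal field at a point disturbs a
pattern only by a bounded amount.

\begin{lem}\label{insert}
Let $T$ be a pattern, let $z\in N_T$ lie on no seam, and put
$r=\ell s_T(z)/40$. Then $\val_t(T|z)$ is a sum of at most $(\kappa+2)^{16}$
terms $\pm r^{-2}(\val_tT')(\,\cdot\,,O_t)$. Each $T'$ is a diagram with one
more input, of label $0$, and
\[w(T')\leq Ce^{C_0\ell\Lambda}w(T),\qquad|T'|\leq|T|+C .\]
\end{lem}

{\it Proof}: Let $\beta$ be the closed disc of radius $2r$ about $z$. Call a
circle of $T$ {\it near} if its collar meets $\beta$. For a near circle
$(x,\rho)$, (\ref{scale}) gives $s_T(z)\leq3\rho$. Its collar is therefore
wider than $2r$, and contains a disc of radius $r$ lying within distance $4r$
of $z$. The collars being disjoint, at most $16$ circles are near.

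At each near seam, expand $Q_k=1-\sum_{j\leq k}\Pi_j$, so that the seam is
either erased or cut. In each resulting term consider the pattern containing
$z$. Its near circles are now external. Move each of them concentrically by
modulus $L$, an input inward and an output outward, and attach a symbol $E_j$
with the same label. By covariance this does not change the value. The moved
collar is at distance at least $(1-e^{-2\ell})\rho\geq\ell\rho>2r$ from $z$,
and is disjoint from the other collars of that pattern. So no collar of the
pattern meets $\beta$, and we may add the input of center $z$ and radius $r$.
This is the diagram $T'$.

We have attached at most $16$ symbols. We have destroyed at most $33$ links,
namely those adjacent to a near seam and the one containing $z$. By Lemma
\ref{geometry}(d), each lost link multiplies the weight by at most
$Ce^{L\Lambda}$. By Lemma \ref{geometry}(a), erasing and cutting do not increase
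any volume, and leave the scale function at $z$ at most $Cs_T(z)$. By (b), (c)
and (d), moving the circles and adding the input increase the volumes by at
most $C$. $\pfbox$

Put
\[a_\kappa=\frac{L\gamma}{2C_1+2}<1 .\]

\begin{prop}\label{variation}
For each diagram $T$ there is a signed measure $\mu_T$ on the diagrams with one
more input of label $0$, not depending on the deformation, such that
\begin{equation}\label{hier}
\partial_t\val_tT=\int(\val_tT')(\,\cdot\,,O_t)\,d\mu_T(T')
\end{equation}
and, for $0\leq a\leq a_\kappa$,
\begin{equation}\label{cost}
\int w(T')e^{a|T'|}\,d|\mu_T|(T')\leq M\,|T|\,w(T)e^{a|T|},\qquad
M=\frac C\gamma(\kappa+2)^{C_0}e^{C_0\ell\Lambda}.
\end{equation}
\end{prop}

{\it Proof}: By the Leibniz rule it suffices to treat a single symbol or a
single pattern. Regard $A_L$ as a pattern. By (\ref{Ycov}), (\ref{flowD}) and
Duhamel's formula,
\[\partial_t\val_tE_k=-\val_tE_k\circ\int_{A_L}\val_t(A_L|z)\,d^2z
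\circ\val_tE_k ,\]
where both labels of $A_L$ are $k$. Lemma \ref{insert} puts this in the
required form.

Let $T$ be a pattern. Apply (\ref{flow}) to each amplitude in the expansion of
its value, and regroup. We obtain
\begin{align}
\partial_t\val_tT={}&\int_{N_T}\val_t(T|z)\,d^2z
+\sum_{\rm inputs}\val_tT\circ_i\A_t-\A_t\circ\val_tT\nonumber\\
&-\sum_{\rm seams}\val_tT^{\rm out}\circ(\A_tP_k-P_k\A_t)\circ
\val_tT^{\rm in}.\label{dT}
\end{align}
Here $k$ is the label of the seam, and $T^{\rm out}$, $T^{\rm in}$ are obtained
by cutting along it. A circle next to $\A_t$ receives its labels from
(\ref{Ain}), (\ref{Aout}) and $P_k=\sum_{j\leq k}\Pi_j$.

The first term is handled by Lemma \ref{insert}, since
$\int_{N_T}r^{-2}d^2z=C|T|$. By (\ref{count}) there are at most $C|T|$ other
terms, so it remains to bound each of them by $Mw(T)e^{a|T|}$. Cutting along a
seam does not increase the size, and multiplies the weight by at most
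$Ce^{2L\Lambda}$. The weight does not depend on the external labels. Thus, at
the cost of a power of $\kappa+2$, we need only treat the four kinds of
integrals in (\ref{Ain}) and (\ref{Aout}), attached to a single pattern.

Consider first $\int_{|\xi|<1}\val_tT\circ_iQ_kY_t(\xi)\Pi_k\,d^2\xi$. For
$m\geq0$ form a pattern $T_{i,m}$ as follows. Turn the input $(x_i,\rho_i)$ into
a seam, add concentric seams of radii $e^{-L}\rho_i,\dots,e^{-mL}\rho_i$, and add
a concentric input of radius $e^{-(m+1)L}\rho_i$. Give all these circles the label
$k$. Let $N_m$ be the annulus adjacent to the new input. By covariance and
(\ref{redundant}), the integral equals
\begin{equation}\label{shells}
\sum_{m\geq0}\int_{N_m}\val_t(T_{i,m}|z)\,d^2z\circ_i(\val_tE_k)^{m+1}.
\end{equation}
The pattern $T_{i,m}$ has at least $m$ new links. By Lemma \ref{geometry}(c),(d),
\[w(T_{i,m})\,w(E_k)^{m+1}\leq Ce^{L\Lambda}e^{-mL\gamma}w(T),\qquad
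|T_{i,m}|+m+1\leq|T|+C+(C_1+1)m,\]
and $N_m$ has volume at most $C_1$. Apply Lemma \ref{insert} to each integrand.
Since $a(C_1+1)\leq L\gamma/2$, the $m$-th term contributes at most
$C(\kappa+2)^{16}e^{C_0\ell\Lambda}e^{-mL\gamma/2}w(T)e^{a|T|}$ to the left side
of (\ref{cost}). The sum of $e^{-mL\gamma/2}$ over $m$ is at most $C/\gamma$.

The integral $\int_{|\xi|>1}\Pi_kY_t(\xi)Q_k\circ\val_tT\,d^2\xi$ is treated in
the same way. The new circles are now placed outside the output, and the symbols
$E_k$ are attached to the new output.

The other two kinds reduce to these. For $j<k$ we have $Q_j\Pi_k=\Pi_k$, and so
\begin{align*}
\Pi_jY_t(\xi)\Pi_k&=\bigl(\Pi_jY_t(\xi)Q_j\circ\nu_t(A_L)\Pi_k\bigr)\val_tE_k,\\
\Pi_kY_t(\xi)\Pi_j&=\val_tE_k\,\bigl(\Pi_k\nu_t(A_L)\circ Q_jY_t(\xi)\Pi_j\bigr).
\end{align*}
Integrating the first line over $|\xi|>1$ and the second over $|\xi|<1$ gives the
integrals just treated, for the pattern $A_L$. We then compose with $T$, suitably
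relabelled. $\pfbox$

The diagrams and measures constructed above are Borel functions of the centers and
radii in $T$, so (\ref{hier}) may be iterated.

\section{The convergence of marginal deformations}

For a series $f=\sum f_jt^j$ with coefficients in a normed space, write $f\ll g$ if
$\|f_j\|\leq g_j$ for all $j$. If $O_t=\sum O^{(j)}t^j$, put
\[U(t)=\sum_{j\geq0}\|O^{(j)}\|\,\frac{t^{j+1}}{j+1}.\]

\begin{thm}\label{main}
Let a unitary conformal field theory be given. For each $\ell$ and $\kappa$ there is
a number
\[R=R(\ell,\kappa)\leq C(\kappa+2)^{C_0}\gamma_\kappa^{-2}e^{C_0\ell\Lambda_\kappa}\]
with the following property. For every formal marginal deformation, every
$\ell$-separated configuration $X$ and all $k_0,\dots,k_n\leq\kappa$,
\begin{equation}\label{bound}
\Pi_{k_0}\nu_t(X)(\Pi_{k_1}\otimes\cdots\otimes\Pi_{k_n})\ll
\frac{e^{(b+1)\vol X}}{1-RU(t)},\qquad
(D_t-D)P_\kappa\ll\frac{RU(t)}{1-RU(t)}.
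\end{equation}
Consequently, if $O_t$ converges near $t=0$, then there are radii
$r_\kappa\geq e^{-o(\kappa)}$ such that $D_tP_\kappa$, and the amplitudes of all
configurations between states in the bands $V_0,\dots,V_\kappa$, converge for
$|t|<r_\kappa$.
\end{thm}

{\it Proof}: For each diagram define $I_0(T)=\val_0T$ and
\begin{equation}\label{picard}
I_{p+1}(T)(t)=\int_0^tdu\int I_p(T')(u)(\,\cdot\,,O_u)\,d\mu_T(T').
\end{equation}
We claim that for all $T$ and all $0<a\leq a_\kappa$,
\begin{equation}\label{Ip}
I_p(T)\ll w(T)e^{a|T|}\bigl(MU(t)/a\bigr)^p .
\end{equation}
For $p=0$ this is Proposition \ref{initial}, which also gives the bound for $a=0$.
Assume the claim for $p$, and use it with $a'=ap/(p+1)$ in place of $a$. Since
$O_t\ll U'(t)$, (\ref{cost}) gives
\[I_{p+1}(T)\ll M\,|T|\,w(T)e^{a'|T|}\Bigl(\frac M{a'}\Bigr)^p\frac{U(t)^{p+1}}{p+1}.\]
Now $|T|e^{a'|T|}\leq\frac{p+1}{ea}e^{a|T|}$ and $(a/a')^p\leq e$. This proves
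(\ref{Ip}) for $p+1$.

The series $I_p(T)$ is divisible by $t^p$, and $\sum_pI_p(T)$ satisfies
(\ref{hier}) with the correct constant term. As (\ref{hier}) determines the
coefficients recursively, this sum is $\val_tT$. Taking $a=a_\kappa$ and any
$R\geq M/a_\kappa$, we get
\begin{equation}\label{all}
\val_tT\ll\frac{w(T)e^{a_\kappa|T|}}{1-RU(t)} .
\end{equation}
For a pattern without seams this is the first bound in (\ref{bound}).

Next, $\Pi_kY_t(e^{i\theta})\Pi_k=\val_t(A_L|e^{i\theta})\circ\val_tE_k$. By
(\ref{flowD}), Lemma \ref{insert} and (\ref{all}),
\[\partial_tD_t\,P_\kappa\ll C(\kappa+2)^{C_0}e^{C_0\ell\Lambda_\kappa}
\frac{U'(t)}{1-RU(t)} .\]
Integrating, and enlarging the constants in $R$, gives the second bound.

Suppose that $O_t$ converges. Then so does $U$, and the series in (\ref{bound})
converge wherever $RU(|t|)<1$. Any configuration becomes $\ell$-separated when its
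inputs are shrunk and its output is enlarged. This changes the amplitude by operators
$e^{\tau D_t}$, which converge in the same disc. So this disc serves for all
configurations. Finally,
$\limsup_\kappa\kappa^{-1}\log R(\ell,\kappa)\leq C_0\ell$ for each $\ell$. Letting
$\ell=\ell(\kappa)$ tend to zero slowly enough, we have $R\leq e^{o(\kappa)}$. Since
$U(0)=0$, this gives $r_\kappa\geq e^{-o(\kappa)}$. $\pfbox$

\begin{rema}\label{exist}
{\em Suppose that $(\nu_t,D_t,O_t)$ is covariant and marginal modulo $t^{p+1}$ and
satisfies the variational formulas modulo $t^p$. Then (\ref{all}) holds modulo
$t^{p+1}$. By the proof of Proposition \ref{variation} and covariance, the right sides
of (\ref{flow}) and (\ref{flowD}) converge absolutely modulo $t^{p+1}$. They define
$\nu_t$ and $D_t$ modulo $t^{p+2}$, and covariance persists. To see this, let
$\mathcal F(X)$ be the right side of (\ref{flow}). By (\ref{Ycov}) and (\ref{Ain}), on
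inputs in $V_k$ the difference
$\mathcal F(X\circ_iA_\tau)-\mathcal F(X)\circ_ie^{-\tau D_t}$ equals
\[\int_{A_\tau}\nu_t(X)\circ_i(1-Q_k-P_{k-1})Y_t(\xi)e^{-\tau D_t}\,d^2\xi
=\nu_t(X)\circ_i\partial_te^{-\tau D_t}.\]
The computation at the output is the same. The case of two coincident unit discs,
where $\mathcal F=0$, gives $\mathcal F(A_\tau)=\partial_te^{-\tau D_t}$. Thus the only
condition to be met at the next order is $D_tO_t=2O_t$.}
\end{rema}

In practice the field $O_t$ is not given in advance, but is determined by the deformed
theory. Say that the deformation is {\it analytically parametrized} if
\begin{equation}\label{feedback}
O_t=f(y_t),\qquad\partial_ty_t=F(y_t,c_t)
\end{equation}
for some $y_t\in\C^m[[t]]$ and some holomorphic germs $f$ and $F$ at the initial values.
Here $c_t$ is a finite list, each entry of which is either a matrix coefficient of
$D_t|_{V_0}$, or the integral of a matrix coefficient of $\nu_t(X)$ between vectors of
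$V_0$ against a finite measure on a compact set of configurations.

The basic example is parallel transport. Let $\pi_t$ be the projection of $V_0$ onto the
eigenvalues of $D_t$ issuing from a given eigenvalue of $D$, and call $v_t$ {\it parallel}
if $v_t=\pi_tv_t$ and $\partial_tv_t=(\partial_t\pi_t)v_t$. The operator $\pi_t$ is a
holomorphic function of $D_t|_{V_0}$, and $\partial_tD_t$ is given by (\ref{flowD}). So a
deformation in which $O_t$ is parallel is analytically parametrized. This is the equation
of a geodesic of the Zamolodchikov metric \cite{Z}, \cite{Ku}, at a point where all
marginal fields remain marginal. Similarly, a deformation of a superconformal theory by
\[O_t=G(-\tfrac12)\bar G(-\tfrac12)\phi_t,\]
in which the two supercurrents and the field $\phi_t$ of dimension one are parallel, is
analytically parametrized. For the modes of a supercurrent are contour integrals of
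amplitudes with two inputs.

\begin{cor}\label{param}
In an analytically parametrized formal marginal deformation, $O_t$ converges. Hence all
the conclusions of Theorem \ref{main} hold.
\end{cor}

{\it Proof}: The configurations in a compact set are $\ell$-separated for some $\ell$, and
have bounded volume. By (\ref{Ip}) and (\ref{bound}) with $\kappa=0$, we have
$c_t-c_0\ll KU/(1-RU)$ for some constant $K$. Let $\eta$ be the series whose coefficients
are the norms of those of $y_t-y_0$. There are convergent series $\tilde f$, $\tilde F$ with
nonnegative coefficients such that
\[U'\ll\tilde f(\eta),\qquad\eta'\ll\tilde F\bigl(\eta,\,KU/(1-RU)\bigr).\]
By induction on the degree, $(U,\eta)$ is majorized by the solution, vanishing at $t=0$, of
the system obtained by replacing $\ll$ with equality. That system is an analytic ordinary
differential equation, so its solution converges. $\pfbox$

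One cannot expect the radii $r_\kappa$ to be bounded below, because eigenvalues from
different bands may meet. Nevertheless the estimate $r_\kappa\geq e^{-o(\kappa)}$ controls the
whole spectrum in a fixed disc. Given configurations $X$, $X'$ and an input $i$ of $X$, let
$\varphi(t,\tau)$ be a matrix coefficient of $\nu_t(X\circ_i(A_\tau\circ_1X'))$ between vectors
of $V_0$, and put
\[\Phi(t,\Delta)=\int_0^\infty e^{\tau\Delta}\varphi(t,\tau)\,d\tau .\]
At $t=0$ this is a matrix coefficient of $\nu(X)\circ_i(D-\Delta)^{-1}\nu(X')$. Its poles are
the dimensions of the states exchanged between $X$ and $X'$.

\begin{thm}\label{spectrum}
Suppose that $O_t$ converges near $t=0$. There is an $r>0$, independent of $X$ and $X'$, such
that $\Phi(t,\Delta)$ converges for $|t|<r$ and $\re\Delta$ sufficiently negative, and extends
meromorphically to $\{|t|<r\}\times\C$. For each fixed $t$ in this disc, $\Phi(t,\cdot)$ is
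meromorphic on $\C$.
\end{thm}

{\it Proof}: Choose $r$ inside the disc of convergence of $U$, with $R(\frac1{10},0)U(r)<1$.
Shrinking inputs and enlarging outputs of $X$ and $X'$ has two effects. It composes the
external vectors with operators $e^{\tau_0D_t}|_{V_0}$, which are holomorphic and invertible for
$|t|<r$. It also shifts $\tau$, which multiplies $\Phi$ by an exponential and adds a function
holomorphic on $\{|t|<r\}\times\C$. So we may assume that $X$ and $X'$ are
$\frac1{10}$-separated. By Lemma \ref{geometry} the volume of the sewn configuration is
$O(1+\tau)$. Hence $|\varphi(t,\tau)|\leq Ke^{A\tau}$ for $|t|\leq r$ and some constants $K$ and
$A$, and $\Phi$ is holomorphic on
\[W_{-1}=\{|t|<r,\ \re\Delta<-A\}.\]

Fix $\kappa$ and take $\ell=\ell(\kappa)$. We may assume that $r_\kappa\leq r$ and
$RU(r_\kappa)\leq\frac12$. Insert $1=P_\kappa+Q_\kappa$ at the $i$-th input of $X$. The term with
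$P_\kappa$ has Laplace transform $\nu_t(X)\circ_i(D_t-\Delta)^{-1}P_\kappa\nu_t(X')$, which is
meromorphic for $|t|<r_\kappa$. By (\ref{redundant}), the term with $Q_\kappa$ is the value of a
pattern having $\lfloor\tau/L\rfloor$ links of label $\kappa$ in the annulus. By Lemma
\ref{geometry}, its other regions have volume bounded in $\tau$. As $a_\kappa C_1\leq L\gamma_\kappa$,
(\ref{all}) shows that this term is $O(e^{-\tau\Lambda_\kappa})$, uniformly for $|t|<r_\kappa$. So
$\Phi$ extends meromorphically to
\[W_\kappa=\{|t|<r_\kappa,\ \re\Delta<\Lambda_\kappa\}.\]
These extensions agree on the convex intersections, and define $\Phi$ on the domain
$W=\bigcup_{\kappa\geq-1}W_\kappa$.

By the theorem of Kajiwara and Sakai \cite{KaS}, every meromorphic function on a domain in $\C^n$ is
a quotient of two holomorphic functions on that domain. So it suffices to extend a holomorphic
function $g$ on $W$ to $\{|t|<r\}\times\C$. Write $g=\sum_pg_p(\Delta)t^p$; the $g_p$ are entire. Let
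$u$ be the upper semicontinuous regularization of $\limsup_pp^{-1}\log|g_p|$. It is subharmonic or
identically $-\infty$. By Cauchy's estimates, $u\leq-\log r$ for $\re\Delta<-A$, and
$u\leq-\log r_\kappa$ for $\re\Delta<\Lambda_\kappa$. By the three lines theorem,
$\sup_{\re\Delta=x}u(\Delta)$ is a convex function of $x$. It is at most $o(x)$ as $x\to+\infty$, so it
is nonincreasing. Hence $u\leq-\log r$ everywhere, and Hartogs' lemma shows that the series for $g$
converges locally uniformly on $\{|t|<r\}\times\C$.

Since $\Phi$ is holomorphic on $W_{-1}$, its polar set contains no line $\{t\}\times\C$. This proves the
last assertion. $\pfbox$

Finally we compare the series with actual families. Let $Z^t$, for $t$ in a real interval about $0$, be
unitary conformal field theories with the same state spaces and central charge, jointly continuous in $t$
and in the surface. Suppose that $V_0$ is the spectral subspace of every $D_t$ for $[0,\Lambda_0)$, and that
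$\Lambda_0$ stays at a positive distance from the spectra. We say that the family is {\it generated by} a
continuous function $O_t\in V_0$ if $D_tO_t=2O_t$, and the blocks of $D_t$ and $\nu_t$ on $V_0$ are
continuously differentiable in $t$ and satisfy (\ref{flow}) and (\ref{flowD}).

\begin{cor}\label{family}
Suppose that such a family is generated by a function $O_t$ which is real analytic, or which satisfies
(\ref{feedback}), as it does along a geodesic. Then $D_t|_{V_0}$ and all genus zero amplitudes between states
of $V_0$ are real analytic near $t=0$, and equal the sums of their perturbation series on an interval
independent of the configuration. In particular, near $t=0$ they are determined by $Z^0$ and by the function
$O_t$ in the first case, and by $Z^0$, $f$, $F$ and $y_0$ in the second.
\end{cor}

{\it Proof}: Take $\kappa=0$, so that only the band $V_0$ occurs. The proof of Theorem \ref{stable} uses
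compactly many surfaces, so $b$ may be chosen independent of $t$ near $0$. Hence Proposition \ref{initial} holds
for each $Z^t$, with the same weights. Proposition \ref{variation} also holds, with the same proof. Integrate
(\ref{hier}) and iterate it $p$ times. The argument for (\ref{Ip}) bounds the remainder by
\[w(T)e^{a|T|}\Bigl(\frac Ma\Bigl|\int_0^t\|O_u\|\,du\Bigr|\Bigr)^p ,\]
which tends to zero for small $t$. Thus $\val_tT=\sum_pI_p(T)(t)$, with $I_p$ given by (\ref{picard}). By
(\ref{flowD}), $D_t|_{V_0}$ has an expansion of the same kind. This proves the corollary when $O_t$ is analytic.

In the second case, these expansions express $c_t$ as a functional of $O$, defined for any bounded continuous
function $O$ on a short interval. Since $I_p$ is $p$-linear in $O$, the same estimates show that the values of this
functional at $O$ and $\tilde O$ differ by at most a constant times $|\int_0^t\|O_u-\tilde O_u\|\,du|$. By
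Gronwall's inequality, (\ref{feedback}) then has at most one solution with the given $y_0$. It has a formal
solution, computed recursively, and this converges by the majorant argument of Corollary \ref{param}. So $y_t$ and
$O_t$ are analytic, and the first case applies. $\pfbox$

\end{document}
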